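\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Aut}{\operatorname{Aut}}

\title[Rigidity of buildings of Poincar\'e duality type]{Quasi-isometric rigidity of buildings\\ of Poincar\'e duality type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study thick regular locally finite buildings whose Weyl group is irreducible and non-affine and has as its nerve a pseudomanifold of dimension at least two. This includes all irreducible non-affine virtual Poincar\'e duality Coxeter groups of dimension at least three. We prove that every quasi-isometry between two such buildings is at bounded distance from a unique isomorphism. No hyperbolicity and no group action are assumed. We deduce Mostow rigidity for uniform lattices, and the quasi-isometry classification of two families of groups: graph products of finite groups over flag manifolds, and right-angled Coxeter groups defined by spherical buildings.
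\end{abstract}

\maketitle

\section{Introduction}

The rigidity of a Coxeter group depends on how much of its wall structure can be seen from far away. Caprace and Przytycki \cite{CP} call a Coxeter group \emph{bipolar} if each wall coarsely separates its Cayley graph into exactly two pieces, and they prove that all Coxeter generating sets of such a group are conjugate. Their first examples are the Coxeter groups acting properly and cocompactly on contractible manifolds. The quasi-isometries in their proof come from a change of generating set, and respect walls for an algebraic reason. An arbitrary quasi-isometry need not respect walls, as cocompact reflection groups of $\mathbf H^n$ show. We prove that it has to do so as soon as the walls branch.

Let $(W,S)$ be a Coxeter system with $S$ finite. Its \textbf{nerve} is the simplicial complex formed by the subsets of $S$ generating finite groups. A finite complex of pure dimension $k$ is a \textbf{pseudomanifold} if each $(k-1)$-simplex lies in exactly two $k$-simplices, and any two $k$-simplices are joined by a chain of such adjacencies. If $W$ is an irreducible virtual Poincar\'e duality group of dimension $n\geq 2$, then its nerve is a pseudomanifold of dimension $n-1$ \cite[Theorem~10.9.2]{Davis}.

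By a \textbf{thick building} of type $(W,S)$ we always mean a regular locally finite one: each panel of type $s$ has $q_s+1$ chambers, where $2\leq q_s<\infty$. We view a building as its set of chambers with the gallery metric. Isomorphisms are allowed to act on types by an isomorphism of Coxeter diagrams.

\begin{thm}\label{thm:main}
Let $X$ and $X'$ be thick buildings whose types are irreducible and non-affine, with nerves that are pseudomanifolds of dimension at least two. Then every quasi-isometry $f\colon X\to X'$ is at bounded distance from a unique isomorphism. The bound depends only on $X,X'$ and the constants of $f$.
\end{thm}

In particular, the coarse geometry of $X$ determines its Coxeter diagram, its parameters and its walls. There are examples in every dimension, since the right-angled Coxeter group of any flag triangulation of a closed connected manifold of dimension at least two qualifies, unless the triangulation is a join. There are also Kac--Moody examples containing flats, such as the simply laced diagram consisting of two triangles joined by an edge, whose nerve is a $3$-sphere.

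\begin{cor}\label{cor:mostow}
Let $X,X'$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[(i)]
\item Every isomorphism from a uniform lattice of $\Aut(X)$ to a uniform lattice of $\Aut(X')$ is the conjugation by an isomorphism $X\to X'$.
\item Every finitely generated group quasi-isometric to $X$ acts properly and cocompactly on $X$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:graph}
Let $L,L'$ be flag pseudomanifolds of dimension at least two which are not joins. Let $G,G'$ be graph products over $L,L'$ of finite groups of order at least three. Then $G$ and $G'$ are quasi-isometric if and only if some isomorphism $L\to L'$ preserves the orders of the vertex groups. If $L$ has no induced square, then every finitely generated group quasi-isometric to $G$ is abstractly commensurable with $G$.
\end{cor}

The theorem also applies to certain Coxeter groups themselves. The groups in the next statement all contain $\Z^2$. The analogue in rank two is due to Bounds and Xie \cite{BX}.

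\begin{cor}\label{cor:racg}
Let $\Delta,\Delta'$ be finite thick irreducible spherical buildings of rank at least three, viewed as flag complexes. Every quasi-isometry between their right-angled Coxeter groups is at bounded distance from an isomorphism of the Davis complexes. In particular, these groups are quasi-isometric if and only if $\Delta\cong\Delta'$.
\end{cor}

Rigidity of quasi-isometries was proved for irreducible affine buildings of dimension at least two by Kleiner--Leeb \cite{KL} and Kramer--Weiss \cite{KW}, and for Fuchsian buildings by Bourdon--Pajot \cite{BP} and Xie \cite{Xie}. The affine proofs depend on the abundance of flats. The Fuchsian proofs depend on a Loewner structure on a one-dimensional boundary, and Clais \cite{Clais} discusses the difficulty of extending them even to right-angled buildings modelled on $\mathbf H^3$ and $\mathbf H^4$. In Theorem~\ref{thm:main} the Weyl group usually has both flats and directions of negative curvature, so that neither approach is available.

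The hypothesis on the nerve cannot be weakened to bipolarity (Example~\ref{ex}). We do not treat reducible types, nor the general $2$-spherical types, which form the other family of examples in \cite{CP}.

Our proof takes place inside the building. A quasi-isometry induces an isomorphism $\Phi$ between the spaces of top-dimensional mod $2$ cycles. We apply $\Phi$ to a random apartment. The probabilities that the resulting cycle passes through the chambers of $X'$ form, after normalisation, a submartingale which is bounded in $L^p$ at a critical exponent $p$. This forces $\Phi$ to be induced by an isomorphism near most chambers. A comparison of two Poincar\'e series then shows that there are no exceptional chambers at all.

The exponent $p$ was found by L\'opez Neumann \cite{LN}, who identified it with the threshold for top-degree $\ell^p$-homology when the nerve is orientable. Testing a map on an extremal family at a critical exponent is the strategy of \cite{BP}, and the passage to typical points is in the spirit of coarse differentiation \cite{EFW}. The idea of recovering chambers from coarse half-spaces is taken from \cite{CP}.

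\medskip
Section~\ref{sec:cox} contains the results on Coxeter groups, and Section~\ref{sec:build} those on apartments. In Section~\ref{sec:sections} we show how to recognise an isomorphism from its effect on one family of apartments. Theorem~\ref{thm:main} is proved in Section~\ref{sec:rigidity} and the corollaries in Section~\ref{sec:app}. The isomorphism $\Phi$ is constructed in Appendix~\ref{app}.

\section{Coxeter groups}\label{sec:cox}

\subsection{Preliminaries}

We identify $W$ with the vertex set of its Cayley graph, with length $\ell$ and distance $d$. We write $u\leq v$ if $u$ lies on a geodesic from $1$ to $v$, and put $\Cone(u)=\{v\mid u\leq v\}$. This is the intersection of the half-spaces containing $u$ but not $1$.

Let $V$ be the space of the geometric representation, with simple roots $\alpha_s$ and Tits form $B$. Let $\bar V$ be the quotient of $V$ by the radical of $B$. A root $\beta$ defines the half-space $H_\beta=\{w\mid w^{-1}\beta>0\}$. The complement of a half-space $H$ is denoted by $-H$. The \textbf{height} of a vector is the sum of its coordinates.

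\begin{defin}
The system $(W,S)$ is \textbf{admissible} if it is irreducible, $B$ is indefinite, and $\dim\bar V\geq 4$.
\end{defin}

The types in Theorem~\ref{thm:main} are admissible: $B$ is indefinite because $W$ is neither finite nor affine, and a $2$-simplex of the nerve spans a positive definite $3$-space. Throughout Sections~\ref{sec:cox}--\ref{sec:rigidity} all Coxeter systems are admissible. We use the following known facts.
\begin{enumerate}[(C1)]
\item If $B(\beta,\gamma)\geq1$, then one of $H_\beta,H_\gamma$ contains the other \cite{BH}.
\item There are only finitely many sets of the form $u^{-1}\Cone(u)$ \cite{BH}.
\item The size of a family of pairwise crossing walls is bounded \cite{NR}.
\item Every vertex has a neighbour which is farther from a given wall \cite[Corollary~2.2]{CP}.
\item The image of $W$ in the orthogonal group $O(\bar V)$ is Zariski dense \cite{BdlH}.
\end{enumerate}

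\subsection{Intersections of half-spaces}

The following statement extends a theorem of Caprace and R\'emy on pairs of half-spaces \cite[Theorem~14]{CR}.

\begin{prop}\label{prop:thick}
Let $H_1,\dots,H_k$ be half-spaces with a common vertex. Suppose that $k\leq3$, or that their complements also have a common vertex. Then $\bigcap H_i$ contains half-spaces arbitrarily far from $1$. In particular, it contains arbitrarily large balls.
\end{prop}

Applying this to $H$ and $-H'$ gives a consequence that we use repeatedly.

\begin{cor}\label{cor:nest}
If a half-space $H$ lies in a bounded neighbourhood of a half-space $H'$, then $H\subset H'$.
\end{cor}

For the proof of the proposition, normalise the positive roots to have height one, and let $E$ be the set of their accumulation points. Its elements are the \textbf{limit roots} of \cite{HLR}. They are isotropic and have non-negative coordinates, and $W$ permutes the rays through them. By the Perron--Frobenius theorem their images in $\bar V$ are non-zero. Call $e\in E$ \textbf{generic} if, for each non-zero proper subspace $U\subset\bar V$ spanned by roots, the image of $e$ is not the sum of an isotropic vector of $U$ (possibly zero) and a vector of $U^\perp$. This condition is $W$-invariant, and it implies that $e$ is orthogonal to no root.

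\begin{lemma}\label{lem:generic}
There is a generic limit root.
\end{lemma}

\begin{proof}
Let $Q\subset\bar V$ be the isotropic cone. If $U$ is degenerate, let $P_U=B(\cdot,\gamma)$ for a non-zero $\gamma\in U\cap U^\perp$. Otherwise let $P_U(x)=B(\pi x,\pi x)$, where $\pi$ is the orthogonal projection to $U$. The polynomial $P_U$ vanishes on the sums to be avoided. It does not vanish on all of $Q$, since $Q$ spans $\bar V$ and a quadratic form vanishing on $Q$ is a multiple of $B$.

Let $E_0\subset E$ be a minimal non-empty closed invariant set. Suppose that $P_U$ vanishes on a non-empty open subset of $E_0$. Finitely many translates of this subset cover $E_0$, so some finite product $\prod_i P_U(w_i\,\cdot)$ vanishes on an orbit $We$. By (C5) it vanishes on $O(\bar V)e$. By analyticity, one factor vanishes on the orbit of $e$ under the identity component of $O(\bar V)$. That orbit meets every line of $Q$, which is a contradiction. Thus each of the countably many $P_U$ has nowhere dense zero set in $E_0$, and Baire's theorem applies.
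\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thick}]
We may assume that $H_i=H_{\beta_i}$ with all $\beta_i$ positive. Let $r_i$ be the corresponding reflections and let $T=\bigcap H_i$. We start with an observation.

\smallskip
$(*)$ \emph{If $e\in E$ and finitely many roots $\gamma_j$ satisfy $B(e,\gamma_j)<0$, then $\bigcap H_{\gamma_j}$ contains half-spaces arbitrarily far from $1$.}

\smallskip\noindent
Indeed, let $\eta_n$ be distinct positive roots whose normalisations tend to $e$. Then $B(-\eta_n,\gamma_j)\to+\infty$, so $H_{-\eta_n}$ and $H_{\gamma_j}$ are nested for large $n$. The former is the smaller one, since its distance from $1$ tends to infinity.

Now fix a generic limit root $e$.

\smallskip\noindent\textbf{Case where the complements contain a vertex $y$.}
If $v\notin H_i$, then $r_iv$ is closer to $1$ and farther from $y$ than $v$ is. Since $|d(v,y)-d(v,1)|\leq\ell(y)$, every vertex is moved into $T$ by a product of at most $\ell(y)$ of the $r_i$. So finitely many translates of $T$ cover $W$. As $e$ is orthogonal to no root, $(*)$ gives arbitrarily distant half-spaces which are cut by none of the walls defining these translates. Each such half-space lies in one of the translates.

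\smallskip\noindent\textbf{Case where $k\leq3$.}
Put $e_0=e$. As long as $B(e_n,\beta_i)>0$ for some $i$, put
$$e_{n+1}=r_ie_n=e_n-2B(e_n,\beta_i)\beta_i.$$
If the process stops, then $(*)$ applies to the last $e_n$ and the $\beta_i$. Otherwise the $e_n$ converge to some $e_\infty$, because their coordinates are non-negative and non-increasing. Let $U$ be the span of those $\beta_i$ which are used infinitely often. The steps tend to zero, so $e_\infty\perp U$. For large $n$ we have $e_n=e_\infty+u$ with $u\in U$. Since $e_n$ and $e_\infty$ are isotropic, so is $u$. The image of $U$ in $\bar V$ is proper, as $k<\dim\bar V$. This contradicts the genericity of $e_n$.

\smallskip
The last assertion follows from (C4).
\end{proof}

\subsection{Recovering vertices from half-spaces}

A \textbf{$K$-quasi-isometry} has both constants at most $K$. A pair of them is \textbf{$K$-inverse} if both compositions move points by at most $K$. Two sets are \textbf{$K$-close} if their Hausdorff distance is at most $K$.

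\begin{prop}\label{prop:pattern}
Let $f\colon W\to W'$ and $g\colon W'\to W$ be $K$-inverse $K$-quasi-isometries. Suppose that each wall of $W$ bounds a half-space whose image under $f$ is $K$-close to a half-space, and likewise for $g$. Then $f$ is at distance at most $C(K,W,W')$ from an isometry $\theta$. For each half-space $H$, the set $\theta(H)$ is the only half-space at finite Hausdorff distance from $f(H)$.
\end{prop}

\begin{proof}
Suppose that $f(H)$ is $K$-close to $H'$. By (C4), each vertex of $-H$ is within distance $k$ of a vertex at distance more than $k$ from $H$. If $k$ is large, then $f$ maps the latter vertex into $-H'$. Together with the same argument for $g$, this shows that $f(-H)$ is uniformly close to $-H'$. So every $f(H)$ is uniformly close to a half-space $\varphi(H)$, which is unique by Corollary~\ref{cor:nest}. The map $\varphi$ is a bijection commuting with complements. There is a uniform $r$ such that $f(x)\in\varphi(H)$ whenever $H$ contains the $r$-ball about $x$.

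Fix $x\in W$ and let $\mathcal V=\{\varphi(H)\mid x\in H\}$. Boundedly many members of $\mathcal V$ miss $f(x)$, and by Proposition~\ref{prop:thick} any three members intersect. We show that all members have a common vertex, by the usual argument for biclosed sets of roots.

Choose a vertex missed by the fewest members, and translate it to $1$. By minimality, $H_{\alpha_s}\in\mathcal V$ for all $s$. Suppose that $H_{-\beta}\in\mathcal V$ for a positive root $\beta$, chosen of least height. Pick $s$ with $B(\beta,\alpha_s)>0$. Then $s\beta$ is a positive root of smaller height, so $H_{s\beta}\in\mathcal V$. But $\beta=s\beta+2B(\beta,\alpha_s)\alpha_s$, so $H_{s\beta}\cap H_{\alpha_s}\cap H_{-\beta}$ is empty, a contradiction.

Let $\theta(x)$ be the common vertex. By symmetry $\theta$ is a bijection with $\theta(H)=\varphi(H)$. Since distance counts separating walls, $\theta$ is an isometry and $d(\theta(x),f(x))$ is bounded.
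\end{proof}

\subsection{Growth}

Fix numbers $q_s\geq2$ which agree on conjugate generators. Let $q_w$ be their product along a reduced word for $w$, and put
$$\ZZ(t)=\sum_{w\in W}q_w^{1-t}.$$
Let $p$ be the abscissa of convergence of this series. Since $W$ has exponential growth \cite[Proposition~17.2.1]{Davis}, we have $1<p<\infty$. Define a measure on $W$ by $m(w)=q_w^{1-p}$. Let $W_n$ be the sphere of radius $n$ and let $a_n=m(W_n)$. For a function $F\colon W\to[0,\infty)$ which is non-decreasing with respect to $\leq$, put
$$\|F\|_n=\sum_{w\in W_n}F(w)m(w),\qquad
\Var F=F(1)+\sum_{w<ws}\big(F(ws)-F(w)\big)m(w).$$
The symbol $\lesssim$ denotes an inequality up to a constant factor.

\begin{lemma}\label{lem:growth}
We have $1\leq a_n\lesssim1$. Moreover, with constants independent of $F$,
$$\sup_n\|F\|_n\ \lesssim\ \Var F\ \lesssim\ \liminf_n\|F\|_n.$$
\end{lemma}

\begin{proof}
Clearly $a_{n+k}\leq a_na_k$. By the choice of $p$ we have $a_n^{1/n}\to1$, whence $a_n\geq1$.

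By Proposition~\ref{prop:thick}, for each $u\neq1$ there is a half-space $h_u\subset\Cone(u)$ not containing $u$. By (C2) we can arrange that $u^{-1}h_u$ takes finitely many values. We need two properties of these half-spaces. The first is that, for some $k_0$,
\begin{equation}\label{eq:shadow}
m(h_u\cap W_{\ell(u)+k})\gtrsim m(u)\,a_k\qquad(k\geq k_0).
\end{equation}
To see this, let $r$ be the reflection of $j=u^{-1}h_u$. For $v\in W_{k-\ell(r)}$, one of $v,rv$ lies in $j$. Since $1\notin j$, this element can be prolonged by boundedly many letters to an element of $j\cap W_k$. The resulting map has bounded fibres and changes $m$ by a bounded factor. Hence $m(j\cap W_k)\gtrsim a_{k-\ell(r)}\gtrsim a_k$, which gives \eqref{eq:shadow}.

The second property is the following.

\smallskip
$(**)$ \emph{For each $v$, the set $\{u\mid v\in h_u\}$ is a union of boundedly many sequences $u_1,u_2,\dots$ such that all neighbours of $u_{i+1}$ lie in $\Cone(u_i)$.}

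\smallskip\noindent
Indeed, two half-spaces containing $v$ but not $1$ are nested or have crossing walls. By (C3) and Dilworth's theorem, these half-spaces form boundedly many chains. Each half-space $h$ equals $h_u$ for boundedly many $u$, since $u$ lies below a shortest element of $h$ and at bounded distance from it. Finally, $d(u,h_u)$ is bounded. So $(**)$ follows by keeping only terms of a chain whose indices are congruent modulo a large constant.

By $(**)$ the sets $h_u$ with $u\in W_n$ have bounded overlap. Then \eqref{eq:shadow} gives $a_{n+k}\geq ca_na_k$ for some $c>0$ and all $n,k\geq k_0$. Since $a_n^{1/n}\to1$, this forces $ca_n\leq1$ for $n\geq k_0$.

The value $F(v)$ is at most $F(1)$ plus the sum of the increments $F(ws)-F(w)$ with $w<ws\leq v$. As $m(\Cone(ws)\cap W_n)\lesssim m(w)$, we get $\|F\|_n\lesssim\Var F$. Conversely, by $(**)$ and telescoping, the sum of the increments with $v\in h_{ws}$ is $\lesssim F(v)$. Integrate this over $v\in W_n$ and use \eqref{eq:shadow}. This bounds the part of $\Var F$ with $\ell(ws)\leq n-k_0$ by a constant times $\|F\|_n$.
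\end{proof}

We record two estimates, valid for $p<t\leq p+1$:
\begin{equation}\label{eq:series}
\ZZ(t)\gtrsim\frac1{t-p},\qquad \sum_{w\in\Cone(u)}q_w^{1-t}\geq c_u\ZZ(t)\quad\text{with }c_u>0.
\end{equation}
The first follows from $a_n\geq1$. The second holds because $\Cone(u)$ contains a half-space, and two translates of a half-space cover $W$.

\section{Apartments}\label{sec:build}

\subsection{Preliminaries}

Let $X$ be a thick building with Weyl distance $\delta$, and put $q(x,y)=q_{\delta(x,y)}$. There are $q_w$ chambers at Weyl distance $w$ from a given one. We write $B_r(x)$ for balls, and $+$ for symmetric difference. We use the complete apartment system and the following standard facts, see \cite[Chapter~5]{AB}.
\begin{enumerate}[(B1)]
\item Apartments are convex, and convex subsets of an apartment are intersections of half-apartments. Every subset of $X$ which is $\delta$-isometric to a subset of $W$ lies in an apartment. A map $W\to X$ sending $s$-adjacent elements to distinct $s$-adjacent chambers, for all $s$, is a $\delta$-isometry onto an apartment.
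\item Let $\alpha$ be a half-apartment of $A$, and let $y\notin A$ lie in a panel on its wall. Then $\alpha\cup\{y\}$ lies in an apartment $A_1$. We have $A\cap A_1=\alpha$, and $A+A_1$ is an apartment. We say that $A_1$ is obtained by \textbf{bending} $A$.
\item If $A,A_1$ are apartments, $x\in A$ and $A\cap B_r(x)\subset A_1$, then $A\cap B_r(x)=A_1\cap B_r(x)$, by counting. Thus $d(x,A+A_1)=d(x,A\setminus A_1)$.
\end{enumerate}

\begin{lemma}\label{lem:random}
Let $o$ be a chamber.
\begin{enumerate}[(i)]
\item Every apartment is a finite sum of apartments containing $o$.
\item There is a probability measure $\PP_o$ on the apartments containing $o$ such that $\PP_o(x\in A)=1/q(o,x)$ for all $x$. Moreover, for each $r$ there is $c>0$ such that for every apartment $A_0\ni o$ and every $x\in A_0$,
$$\PP_o\big(A\cap B_r(x)=A_0\cap B_r(x)\big)\geq c/q(o,x).$$
\end{enumerate}
\end{lemma}

\begin{proof}
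(i) If $o\notin A$, take $x\in A$ nearest to $o$ and a neighbour $y$ of $x$ nearer to $o$. Bending $A$ through $y$ writes $A$ as a sum of two apartments containing $y$. Now use induction on $d(o,A)$.

(ii) Let $C\subset W$ be finite and connected with $1\in C$, and let $\iota\colon C\to X$ be a $\delta$-isometry with $\iota(1)=o$. Let $w\in C$ and $ws\notin C$. If the wall between $w$ and $ws$ does not cut $C$, then $\iota$ extends to $ws$ in exactly $q_s$ ways. Otherwise it extends in exactly one way. Indeed, an extension exists by (B1), and it is determined as the projection of $\iota(u)$ to the panel, for any $u\in C$ beyond the wall.

So the uniform measures on these sets of isometries are compatible as $C$ grows, and they define $\PP_o$. The probability of a given $\iota$ is the inverse of the product of the parameters of the walls cutting $C$. For the first assertion take $C$ to be a minimal gallery. For the second, add to it the $r$-ball about its endpoint.
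\end{proof}

\subsection{Orientations and sections}

We need to let the chamber $o$ go to infinity. The following notion is a form of the combinatorial compactification of Caprace and L\'ecureux \cite{CL}.

\begin{defin}
An \textbf{orientation} of $X$ is a choice of a chamber in each panel, called its \textbf{gate}, such that on any finite set of panels the gates are the projections of a single chamber. We say that $x$ is \textbf{below} $y$ if there is a gallery from $x$ to $y$ each of whose steps goes from the gate of a panel to another chamber of that panel. A set is \textbf{closed} if it contains the gate of every panel it meets. A \textbf{section} is a closed apartment.
\end{defin}

Each chamber $o$ defines an orientation. For it, $x$ is below $y$ when $x$ lies on a minimal gallery from $o$ to $y$, and the sections are the apartments containing $o$. It follows that, for any orientation, a chamber below all the chambers of a panel projects to the gate of that panel.

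\begin{lemma}\label{lem:below}
For each $r$ there is $R$ such that, for every orientation and every $x$, some chamber of $B_R(x)$ is below all the chambers of $B_r(x)$.
\end{lemma}

\begin{proof}
The statement is local, so we may assume that the orientation is defined by a chamber $o$. Suppose first that $z_1,z_2\in B_k(y)$ are below $y$. Identify an apartment containing $o$ and $y$ with $W$, so that $y=1$. Then $z_1,z_2\leq o$, so they have a join $z\leq o$ in the weak order \cite[Section~3.2]{BB}. The chamber $z$ is below $z_1$ and $z_2$. Since there are finitely many pairs of elements of length at most $k$, the distance $d(y,z)$ is bounded in terms of $k$.

Now add the chambers of $B_r(x)$ one at a time, each adjacent to an earlier chamber $y$. Apply the previous paragraph to the lower bound already found and the gate of the panel joining $y$ to the new chamber.
\end{proof}

\begin{lemma}\label{lem:sections}
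Fix an orientation of $X$.
\begin{enumerate}[(i)]
\item Any two non-empty closed sets intersect, and an apartment containing a non-empty closed set is a section.
\item Each wall of a section bounds a closed half-apartment. Every chamber lies in a section, and no two chambers lie in exactly the same sections.
\item A non-empty closed set which meets each panel in $0$ or $2$ chambers is a section.
\item For distinct sections $A,D$ there is a finite or infinite sequence of sections $A=A_0,A_1,\dots$ which ends at or converges to $D$, such that each $A_i\cap A_{i+1}$ is a half-apartment containing $A\cap D$.
\end{enumerate}
\end{lemma}

Here and below, convergence of sets means eventual equality on each ball.

\begin{proof}
(i) The first claim follows from Lemma~\ref{lem:below}. For the second, given a panel meeting the apartment, choose a chamber of the closed set below all the chambers of the panel. Its projection is the gate, and lies in the apartment by convexity.

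(ii) The gates of any two panels on the wall are projections of one chamber of the section. So all gates on the wall are on the same side, and that side is closed. Given $x$, let $o_n$ define the gates on $B_n(x)$. A limit of apartments containing $o_n$ and $x$ is a section containing $x$. Two chambers of a section are separated by a wall, and bending gives a section containing just one of them.

(iii) Let $\zeta$ be the set. Let $s\in S$ act on $\zeta$ by exchanging the two chambers in each $s$-panel. Consider a finite $\{s,t\}$-residue meeting $\zeta$, and let $n$ be the order of $st$. The gates in this residue are the projections of one of its chambers $c$. Every chamber of $\zeta$ in the residue descends to $c$ inside $\zeta$. Starting at $c$ and applying $s,t$ alternately, we ascend for $n$ steps and then descend to $c$ in $n$ steps. Hence $(st)^n$ acts trivially, and $W$ acts on $\zeta$. By (B1) each orbit is an apartment. The orbits are closed, so by (i) there is only one.

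(iv) Fix $z\in A\cap D$. Given $A_i\neq D$, choose $y\in D\setminus A_i$ nearest to $z$. It is adjacent to a chamber $x\in A_i\cap D$. The other chamber of $A_i$ in their panel is not in $D$. By convexity, $A_i\cap D$ lies in the half-apartment of $A_i$ on the side of $x$. Keep that half-apartment and bend through $y$. The result $A_{i+1}$ is a section by (i), and the sets $A_i\cap D$ increase to $D$.
\end{proof}

\section{Correspondences preserving sections}\label{sec:sections}

\begin{defin}
A \textbf{$K$-correspondence} between $X$ and $X'$ consists of $K$-inverse $K$-quasi-isometries $f\colon X\to X'$ and $g\colon X'\to X$, together with sets $I(x')\subset B_K(g(x'))$ and $I(x)\subset B_K(f(x))$ for all $x'\in X'$ and $x\in X$. For $\zeta\subset X$ and $\zeta'\subset X'$ we put
$$\Phi\zeta=\{x' : |\zeta\cap I(x')|\text{ is odd}\},\qquad
\Psi\zeta'=\{x : |\zeta'\cap I(x)|\text{ is odd}\}.$$
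The correspondence \textbf{preserves} a family of subsets of $X$ and $X'$ if $\Phi$ and $\Psi$ restrict to mutually inverse bijections between its members in $X$ and its members in $X'$.
\end{defin}

The maps $\Phi,\Psi$ are additive and respect convergence. If $\Psi\Phi\zeta=\zeta$, then $\Phi\zeta$ is uniformly close to $f(\zeta)$.

\begin{prop}\label{prop:identify}
Let $X,X'$ be oriented thick buildings of admissible types, with a $K$-correspondence preserving sections. Then there is an isomorphism of chamber graphs $\theta\colon X\to X'$ with $\theta(A)=\Phi A$ for every section $A$. The distance from $\theta$ to $f$ is bounded in terms of $K$ and the types.
\end{prop}

\begin{proof}
Write $A'=\Phi A$. The hypotheses are symmetric, so each claim below also holds with $X$ and $X'$ exchanged. Following $f$ by a nearest point map gives a quasi-isometry $f_A\colon A\to A'$ with uniform constants. For sections $A,D$, the set $f(A+D)$ is uniformly close to $A'+D'$. By (B3) this implies that
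\begin{equation}\label{eq:diff}
f_A(A\setminus D)\text{ is uniformly close to }A'\setminus D'.
\end{equation}

\smallskip\noindent\textbf{Step 1.} \emph{Let $A,D,M$ be sections such that $A\cap D$ is a half-apartment. If $M'\supset A'\cap D'$, then $M\supset A\cap D$.}

By \eqref{eq:diff}, the set $A\setminus M$ lies in a bounded neighbourhood of the half-apartment $A\setminus D$. It is a union of half-apartments, so Corollary~\ref{cor:nest} gives $A\setminus M\subset A\setminus D$.

\smallskip\noindent\textbf{Step 2.} \emph{If $\alpha=A\cap D$ is a half-apartment, then so is $A'\cap D'$.}

Join $A'$ to $D'$ by a sequence $(A_i')$ as in Lemma~\ref{lem:sections}(iv). The corresponding sections $A_i$ start at $A$ and converge to $D$. By Step~1 they all contain $\alpha$. Let $x\in A\setminus\alpha$ be adjacent to $\alpha$, and choose $i$ with $x\in A_i\setminus A_{i+1}$. By convexity $A_i\cap A_{i+1}=\alpha$, which lies in both $A$ and $D$. Step~1, with the buildings exchanged, shows that the half-apartment $A_i'\cap A_{i+1}'$ lies in both $A'$ and $D'$. Hence it equals $A'\cap D'$.

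\smallskip
By Lemma~\ref{lem:sections}(i,ii), each wall of $A$ bounds a half-apartment of the form $A\setminus D$ with $D$ a section. By Step~2 and \eqref{eq:diff}, Proposition~\ref{prop:pattern} applies to $f_A$. We obtain an isometry $\theta_A\colon A\to A'$ uniformly close to $f$. It satisfies $\theta_A(A\cap D)=A'\cap D'$ whenever $A\cap D$ is a half-apartment.

\smallskip\noindent\textbf{Step 3.} \emph{If $\alpha=A\cap D$ is a half-apartment, then $\theta_A=\theta_D$ on $\alpha$.}

Identify $D$ with $A$ by the $\delta$-isometry fixing $\alpha$. Then $\sigma=\theta_D^{-1}\theta_A$ is an isometry of $A$ with bounded displacement on $\alpha$. Suppose that $\sigma(x)\neq x$ for some $x\in\alpha$. Choose a half-space $H$ containing $x$ but not $\sigma(x)$. By Proposition~\ref{prop:thick}, the set $\alpha\cap H\cap\sigma^{-1}(-H)$ contains arbitrarily large balls. Their centres have unbounded displacement, a contradiction.

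\smallskip\noindent\textbf{Step 4.} \emph{The maps $\theta_A$ glue to an isomorphism of chamber graphs.}

Let $A,D$ be any sections and let $x\in A\cap D$. Along the sequence of Lemma~\ref{lem:sections}(iv), the chamber $\theta_{A_i}(x)\in A_i'$ is constant by Step~3. Hence $\theta_A(x)\in D'$. By symmetry, $\theta_A(A\cap D)=A'\cap D'$. Thus $\theta_A(x)$ lies in exactly those $D'$ with $x\in D$. By Lemma~\ref{lem:sections}(ii) it does not depend on $A$, and we obtain a bijection $\theta\colon X\to X'$.

Let $x$ be the gate of a panel, and let $y_1,y_2$ be two other chambers of that panel. Take a section $A\ni y_1$, and bend it through $y_2$, keeping the side of $x$. This gives a section $D$. The chambers $\theta(y_1)\in A'$ and $\theta(y_2)\in D'$ are the neighbours of $\theta(x)$ across the wall of the half-apartment $A'\cap D'$. So all three lie in one panel. Thus $\theta$ preserves adjacency, and so does $\theta^{-1}$.
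\end{proof}

\section{Rigidity}\label{sec:rigidity}

A \textbf{cycle} is a set of chambers meeting every panel in an even number of chambers. Apartments are cycles. The main result of this section makes no assumption on the topology of the nerve.

\begin{thm}\label{thm:cycles}
Let $X,X'$ be thick buildings of admissible types, with a $K$-correspondence preserving cycles. Then $f$ is at bounded distance from an isomorphism of chamber graphs. The bound depends only on $K$ and the types.
\end{thm}

We first explain how the main theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:app}, the map $f$ is part of a correspondence preserving cycles. So it is uniformly close to an isomorphism of chamber graphs $\theta$. Panels are the maximal cliques, so for each chamber $x$ the map $\theta$ induces a bijection $\sigma_x\colon S\to S'$.

Let $y_1,y_2$ be neighbours of $x$ of distinct types $s,t$. There is a chamber $z$ closer to both $y_i$ than to $x$ if and only if $st$ has finite order $n$. In that case the nearest such $z$ is at distance $n$ from $x$, and the minimal galleries from $x$ to $z$ form a circuit of length $2n$ with types alternating between $s$ and $t$. This description is preserved by $\theta$. Hence $\sigma_x$ is an isomorphism of Coxeter diagrams, and $\sigma_{y_1}$ agrees with $\sigma_x$ on the star of $s$ in the nerve. An automorphism of a pseudomanifold fixing a maximal simplex pointwise is trivial. Therefore $\sigma_x$ does not depend on $x$, and $\theta$ is an isomorphism of buildings. Uniqueness is part of Lemma~\ref{lem:app}.
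\end{proof}

For the rest of the section we fix a correspondence as in Theorem~\ref{thm:cycles}. Implied constants may depend on it and on the base chambers.

\subsection{The image of a random apartment}

Choose any chambers $o\in X$ and $o'\in X'$, and use them to orient the buildings. Let $\ZZ,p$ and $\ZZ',p'$ be the series and exponents of $X$ and $X'$. Note that $\ZZ(t)=\sum_{x\in X}q(o,x)^{-t}$. For $x'\in X'$ put
$$N(x')=\PP_o(x'\in\Phi A).$$
If $x'\in\Phi A$, then $A$ meets $B_K(g(x'))$. Hence
\begin{equation}\label{eq:upper}
N(x')\lesssim 1/q(o,g(x')).
\end{equation}
For a panel $P\subset X'$ with gate $x'$, define
$$D(P)=\sum_{y'\in P\setminus\{x'\}}N(y')-N(x').$$
This is the expectation of $|\Phi A\cap P|-2\cdot\mathbf 1_{\{x'\in\Phi A\}}$, which is a non-negative integer because $\Phi A$ is a cycle. We call $P$ \textbf{defective} if this integer is positive for some apartment $A\ni o$. In other words, $\Phi A\cap P$ is neither empty nor a pair containing the gate. Defective panels of $X$ are defined in the same way, using $\Psi$ and $o'$.

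If $A_0$ shows that $P$ is defective, then $A_0$ passes near $g(x')$. So does every apartment agreeing with $A_0$ on a ball of bounded radius there, and it has the same image in $P$. Lemma~\ref{lem:random}(ii) therefore gives
\begin{equation}\label{eq:quant}
D(P)\gtrsim 1/q(o,g(x'))\qquad\text{for defective }P.
\end{equation}

Put $h(x')=q(o',x')N(x')$. If $\delta(o',x')=w$ and $x'$ is the gate of $P$, then the mean of $h$ over $P\setminus\{x'\}$ equals $h(x')+q_wD(P)$. For a convex non-decreasing function $\psi\geq0$, let $F_\psi(w)$ be the mean of $\psi\circ h$ over the chambers at Weyl distance $w$ from $o'$. By Jensen's inequality, $F_\psi$ is non-decreasing on $W'$. We write $F_t$ when $\psi(a)=a^t$, with $t\geq1$. Then
\begin{equation}\label{eq:sum}
\sum_{\delta(o',x')=w}N(x')^t=F_t(w)\,q_w^{1-t}.
\end{equation}

\begin{lemma}\label{lem:carleson}
We have $p=p'$ and $\Var F_p<\infty$. Moreover, if $x'_P$ denotes the gate of $P$, then
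$$\sum_{P\subset X'\ \mathrm{defective}}q(o,g(x'_P))^{-p}<\infty.$$
\end{lemma}

\begin{proof}
Since $\Phi$ is injective on cycles, $N$ is not identically zero. To compare exponents we may choose $o'$ with $N(o')>0$. Then $F_t\geq N(o')^t$, and \eqref{eq:upper} and \eqref{eq:sum} show that $\ZZ'(t)$ converges whenever $\ZZ(t)$ does. By symmetry $p=p'$.

Now let $o'$ be arbitrary. By \eqref{eq:upper} and Lemma~\ref{lem:growth}, for some $C$ and all $R\geq1$,
$$\sum_{n\leq R}\|F_p\|_n=\sum_{x'\in B_R(o')}N(x')^p\lesssim\sum_{x\in B_{CR}(o)}q(o,x)^{-p}\lesssim R.$$
So $\liminf\|F_p\|_n<\infty$, and Lemma~\ref{lem:growth} gives $\Var F_p<\infty$. Jensen's inequality and $(a+b)^p\geq a^p+b^p$ yield
$$\big(F_p(ws)-F_p(w)\big)q_w^{1-p}\geq\sum_P D(P)^p,$$
where $w<ws$ and $P$ runs over the $s$-panels whose gate is at Weyl distance $w$ from $o'$. Thus $\sum D(P)^p$, taken over all panels, is finite. We conclude by \eqref{eq:quant}.
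\end{proof}

Call a set $E\subset X'$ \textbf{negligible} if
$$\sum_{x'\in E,\ d(o',x')=n}N(x')^p\longrightarrow0\qquad\text{as }n\to\infty.$$

\begin{lemma}\label{lem:ui}
If $\sum_{x'\in E}q(o',x')^{-p}<\infty$, then $E$ is negligible.
\end{lemma}

\begin{proof}
For $\lambda>0$ let $\psi_\lambda(a)$ be $0$ if $a\leq\lambda$, and $a^p-\lambda^p-p\lambda^{p-1}(a-\lambda)$ if $a\geq\lambda$. Both $\psi_\lambda(a)$ and $a^p-\psi_\lambda(a)$ are convex and non-decreasing. Hence each term of $\Var F_{\psi_\lambda}$ is at most the corresponding term of $\Var F_p$. Each term vanishes for large $\lambda$. By dominated convergence and Lemma~\ref{lem:growth}, we get $\sup_n\|F_{\psi_\lambda}\|_n\to0$ as $\lambda\to\infty$.

Since $p>1$, we have $a^p\leq2\psi_\lambda(a)+C_\lambda$ for some constant $C_\lambda$. So the $n$-th sum in the definition of negligibility is at most
$$2\|F_{\psi_\lambda}\|_n+C_\lambda\sum_{x'\in E,\ d(o',x')=n}q(o',x')^{-p}.$$
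Let first $n$ and then $\lambda$ tend to infinity.
\end{proof}

\subsection{Matched chambers}

We say that $x\in X$ and $x'\in X'$ are \textbf{matched} if
$$x\in A\iff x'\in\Phi A\qquad\text{and}\qquad x'\in A'\iff x\in\Psi A'$$
for all apartments $A\subset X$ and $A'\subset X'$. This notion does not involve $o$ and $o'$. By Lemma~\ref{lem:random}(i), however, it suffices to check it for $A\ni o$ and $A'\ni o'$. Each chamber is matched with at most one chamber, since apartments separate chambers.

\begin{lemma}\label{lem:blowup}
There is $R$ such that $x'\in X'$ is matched whenever no defective panel meets $B_R(x')$ or $B_R(g(x'))$.
\end{lemma}

\begin{proof}
Otherwise there are unmatched chambers $x_n'$ satisfying the hypothesis with $R=n$. Pass to a subsequence such that, for each $r$, the $r$-balls about $x_n'$ and $g(x_n')$ can be identified for all large $n$, compatibly with the Weyl distances, the gates, the maps $f,g$ and the sets $I(\cdot)$. In the limit we obtain pointed buildings $Y,Y'$, with the same types and parameters as $X,X'$, and a $K$-correspondence between them. By Lemma~\ref{lem:below}, the gates in a given ball are the projections of a chamber at bounded distance. So the limiting gates are orientations.

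A sequence of apartments $A_n\ni o$ which stays at bounded distance from $g(x_n')$ subconverges to a section of $Y$. Conversely, every section $A$ of $Y$ arises in this way. Indeed, given $x\in A$ and $r$, choose $z\in A$ below all $y\in A\cap B_r(x)$. For large $n$ the same relations hold in $X$, so that $\delta(o,y)=\delta(o,z)\delta(z,y)$. By (B1) and (B3), some apartment containing $o$ agrees with $A$ on $B_r(x)$.

It follows that $\Psi\Phi A=A$, and that $\Phi A$ meets each panel of $Y'$ in the empty set or in a pair containing the gate. By Lemma~\ref{lem:sections}(iii), the set $\Phi A$ is a section. The same holds for $\Psi$, so the limiting correspondence preserves sections. Let $\theta\colon Y\to Y'$ be given by Proposition~\ref{prop:identify}. Let $y'$ be the base chamber of $Y'$, let $y=\theta^{-1}(y')$, and let $y_n\in X$ correspond to $y$.

The chambers $y_n$ and $x_n'$ are not matched. After passing to a subsequence, this is shown for all $n$ by apartments $A_n\ni o$, or for all $n$ by apartments $A_n'\ni o'$. These apartments stay at bounded distance from the base chambers. In the limit we get a section $A$ of $Y$ for which exactly one of $y\in A$ and $y'\in\Phi A$ holds. This contradicts $\Phi A=\theta(A)$.
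\end{proof}

\begin{cor}\label{cor:neg}
The set of unmatched chambers of $X'$ is negligible, for any choice of $o,o'$. There is at least one matched pair.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:blowup}, an unmatched chamber lies at bounded distance from a defective panel of $X'$, or from the image under $f$ of a defective panel of $X$. The sum of $N^p$ over the chambers of the first kind is finite, by \eqref{eq:upper} and Lemma~\ref{lem:carleson}. The sum of $q(o',\cdot)^{-p}$ over those of the second kind is finite, by Lemma~\ref{lem:carleson} with the buildings exchanged. So they form a negligible set by Lemma~\ref{lem:ui}.

If we choose $o'$ with $N(o')>0$, then $\|F_p\|_n\geq N(o')^p$ for all $n$. Hence $X'$ itself is not negligible.
\end{proof}

\subsection{Absence of defects}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
We now take for $o,o'$ a matched pair, and estimate $\sum_{x'}N(x')^t$ as $t$ decreases to $p$.

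If $x'$ is matched with $x$, then $N(x')=1/q(o,x)$. So the matched chambers contribute at most $\ZZ(t)$. By \eqref{eq:upper} we have $N(x')\lesssim e^{-cn}$ on the sphere of radius $n$ about $o'$, for some $c>0$. By Corollary~\ref{cor:neg}, the unmatched chambers contribute at most $\sum_n\varepsilon_ne^{-cn(t-p)}$, where $\varepsilon_n\to0$. This is $o(1/(t-p))$. Using \eqref{eq:series} we obtain
\begin{equation}\label{eq:final}
\sum_{x'\in X'}N(x')^t\leq(1+o(1))\,\ZZ(t).
\end{equation}

On the other hand, $N(o')=1$ because $o$ and $o'$ are matched. Thus $F_t\geq F_1^t\geq F_1\geq1$. By \eqref{eq:sum}, the left side of \eqref{eq:final} is at least $\ZZ'(t)$. With the symmetric inequality, this shows that $\ZZ'(t)/\ZZ(t)\to1$.

Suppose that some panel $P\subset X'$ is defective. Then $D(P)>0$, so $F_1(u)>1$ for some $u\in W'$, and $F_t\geq F_1(u)$ on $\Cone(u)$. By \eqref{eq:series} and \eqref{eq:sum}, the left side of \eqref{eq:final} is then at least $(1+\varepsilon)\ZZ'(t)$, with $\varepsilon>0$ independent of $t$. This is a contradiction.

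Hence $X'$ has no defective panel, and by symmetry neither has $X$. By Lemma~\ref{lem:sections}(iii), the correspondence preserves the sections of the orientations defined by $o$ and $o'$. Proposition~\ref{prop:identify} completes the proof.
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:mostow}]
(i) An isomorphism $\phi$ of uniform lattices gives a coarsely equivariant quasi-isometry $X\to X'$. Let $\theta$ be the isomorphism close to it. Then $\theta\gamma\theta^{-1}$ and $\phi(\gamma)$ are at bounded distance, hence equal.

(ii) The group quasi-acts on $X$, properly and coboundedly, by quasi-isometries with uniform constants. Replace each of them by the automorphism uniformly close to it. By uniqueness this defines an action, which is still proper and cobounded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graph}]
The group $G$ acts simply transitively on the chambers of a right-angled building with nerve $L$, whose panels are the cosets of the vertex groups \cite[Section~18.1]{Davis}. This building is thick, its type is irreducible and non-affine, and it depends only on $L$ and the orders of the vertex groups. So the first claim follows from Theorem~\ref{thm:main}.

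If $L$ has no induced square, then $G$ is hyperbolic. By Corollary~\ref{cor:mostow}(ii), a group $\Gamma$ quasi-isometric to $G$ acts properly and cocompactly on the cubical realisation of the building. By Agol's theorem \cite{Agol}, both $\Gamma$ and its image in the automorphism group are virtually torsion-free and have separable quasi-convex subgroups. Shepherd \cite{Shepherd} proved that a uniform lattice with separable convex subgroups is, up to conjugacy, commensurable with $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:racg}]
Let $\Delta$ have rank $n$ and Coxeter matrix $(m_{ij})$. The Davis complex $\Sigma$ is a CAT(0) cube complex with all vertex links isomorphic to $\Delta$. The type function of $\Delta$ gives a folding $\Sigma\to[0,1]^n$. Declare two $n$-cubes $(i,\epsilon)$-adjacent if they share their facet over $\{x_i=\epsilon\}$, where $\epsilon\in\{0,1\}$.

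This is a chamber system whose Coxeter matrix has entry $m_{ij}$ at $(i,\epsilon),(j,\epsilon')$ for $i\neq j$, and entry $\infty$ at $(i,0),(i,1)$. Here we use that the parallel copies of an $(n-1)$-cube in $\Sigma$ form a tree. The spherical residues correspond to the cubes of $\Sigma$ and are residues of $\Delta$. Since $\Sigma$ and the links of its cubes of codimension at least three are simply connected, the chamber system is $2$-simply connected. By Tits' local criterion \cite[Theorem~4.9]{Ronan} it is a building. It is thick, its type is irreducible and non-affine, and its nerve is the octahedral $(n-1)$-sphere. Theorem~\ref{thm:main} applies, and an isomorphism of two such buildings is an isomorphism of the cube complexes.
\end{proof}

We finish by showing that bipolarity does not suffice for Theorem~\ref{thm:main}.

\begin{example}\label{ex}
Let $L$ be the boundary of the icosahedron and $v$ one of its vertices. Let $L'$ consist of three copies of the disc spanned by the other vertices, glued along the link of $v$. Let $G,G'$ be the graph products of copies of $\Z/3$ over $L,L'$. The kernel of the retraction of $G$ to the vertex group of $v$ is isomorphic to $G'$. Hence the two buildings are quasi-isometric, although their types differ.

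Any two of the discs in $L'$ form a flag sphere. It follows that the complement of each vertex star in $L'$ is non-empty, connected, and adjacent to every vertex of the link. This gives the three conditions of \cite[Theorem~1.2]{CP}. So both Weyl groups are bipolar.
\end{example}

\appendix
\section{Top-dimensional cycles}\label{app}

This appendix contains the standard homological argument linking quasi-isometries to cycles.

\begin{lemma}\label{lem:app}
Let $X,X'$ be as in Theorem~\ref{thm:main}. Every quasi-isometry $f\colon X\to X'$ is part of a $K$-correspondence preserving cycles, where $K$ depends only on $X,X'$ and the constants of $f$. An automorphism of $X$ at bounded distance from the identity is trivial.
\end{lemma}

\begin{proof}
Let $|X|$ be the geometric realisation of the poset of spherical residues of $X$. It is CAT(0) \cite[Theorem~18.3.1]{Davis}, hence uniformly contractible. It has bounded geometry and is quasi-isometric to $X$. Each chamber $x$ is realised as a cone $|x|$ on the barycentric subdivision of the nerve. Let $n$ be the dimension of $|X|$. All chains are taken mod $2$ and may be infinite.

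Let $z$ be an $n$-cycle of $|X|$. Since the nerve is a pseudomanifold, the cycle condition along the faces through the cone point of $|x|$ says that $z$ contains all or none of the $n$-simplices of $|x|$. Each remaining $(n-1)$-face is shared by exactly the chambers of one panel, and every panel occurs. Thus the $n$-cycles of $|X|$ are the sums $\sum_{x\in\zeta}|x|$, where $\zeta$ is a cycle in the sense of Section~\ref{sec:rigidity}.

Let $g$ be a quasi-inverse of $f$. Using uniform contractibility and induction on skeleta, construct chain maps $f_\#,g_\#$ which send each simplex to a chain uniformly near its image under $f$ or $g$. In the same way, construct chain homotopies of bounded displacement from $g_\#f_\#$ and $f_\#g_\#$ to the identity. As $|X|$ has no $(n+1)$-simplices, $g_\#f_\#z=z$ for every $n$-cycle $z$. Apartments give non-zero $n$-cycles, so $\dim|X'|\geq n$. By symmetry the dimensions agree, and $f_\#,g_\#$ are mutually inverse on $n$-cycles.

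For each $x'\in X'$ choose an $n$-simplex of $|x'|$, and let $I(x')$ be the set of $x$ for which this simplex occurs in $f_\#|x|$. Define $I(x)$ in the same way using $g_\#$. This is the required correspondence.

Finally, an automorphism at bounded distance from the identity is chain homotopic to the identity by a homotopy of bounded displacement. So it fixes every $n$-cycle, and hence every apartment. Since apartments separate chambers, it is trivial.
\end{proof}

\end{document}
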